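\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{theoremx}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tC}{\tilde{C}}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\title{On zero-cycles and the generalized Hodge conjecture for Prym theta divisors}
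\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rational Chow group of zero-cycles on the theta divisor of a Prym variety, and deduce the generalized Hodge conjecture in coniveau one for the theta divisor of a very general Prym variety of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav) of dimension $p\ge 2$, with $\Theta$ symmetric. We write $\CH$ for Chow groups modulo rational equivalence with $\Q$-coefficients. Under the Pontryagin product $*$ the zero-cycles on $A$ form a graded ring
$$\CH_0(A)=\bigoplus_{s=0}^{p}\CH_0(A)_{(s)},$$
where push-forward by multiplication by $m$ acts on $\CH_0(A)_{(s)}$ as $m^s$, see \cite{Bl76} and \cite{B86}. We put $F^k:=\bigoplus_{s\ge k}\CH_0(A)_{(s)}$. For a smooth projective variety $Y$, let $N^cH^i(Y)$ be the space of rational cohomology classes that vanish outside some closed subset of codimension $\ge c$. The generalized Hodge conjecture in coniveau $c$ asserts that $N^cH^i(Y)$ contains every sub-Hodge structure $V\subset H^i(Y)$ with $V^{a,b}=0$ for $b<c$.

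If $\Theta$ is smooth, the kernel of the Gysin map $H^{p-1}(\Theta)\ra H^{p+1}(A)$ is called the primal cohomology of $\Theta$. It has rank $p!-\frac{1}{p+1}\binom{2p}{p}$ and no component of type $(p-1,0)$, cf. \cite[\S 1]{IW15}. Thus, although $\Theta$ is of general type, all of its holomorphic forms come from $A$. The generalized Hodge conjecture predicts that the primal cohomology is supported on a divisor, and the generalized Bloch conjecture predicts that $\CH_0(\Theta)\ra\CH_0(A)/F^p$ is an isomorphism. An irreducible theta divisor has rational singularities by \cite{EL97}, so the same predictions apply to its resolutions.

For a Jacobian, $\Theta$ is resolved by a symmetric product of the curve, whose Chow groups were described in \cite{Co75}. The prediction for the primal cohomology was proved for $p=4$ by Izadi and van Straten \cite{IS95}, and for general $A$ of dimension $5$ by Izadi, Tam\'as and Wang \cite{ITW17}. Both papers realize $A$ as a Prym variety and construct a family of curves in $\Theta$; the second computes its Abel--Jacobi map by degenerating to a Jacobian. For $p=5$, surfaces generating the invariant part of the primal cohomology are given in \cite{CDI19}. The summand of the motive of $\Theta$ that carries the primal cohomology is studied in \cite{Di16}. Injectivity of push-forward on all Chow groups of a Prym theta divisor is asserted in the preprint \cite{Ba16}, and a version for zero-cycles, under additional hypotheses, in \cite{Ba21}. The first assertion is not correct as stated (Remark \ref{rem:curves}), and we use neither. In dimension $p\ge 6$ we know of no earlier result on the coniveau of the theta divisor of a general Prym variety.

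Let $\tC\ra C$ be a connected \'etale double cover of a smooth non-hyperelliptic curve of genus $p+1$, and let $(P,\Xi)$ be its Prym variety, see \cite{Mu74}. Let $Y$ be any projective resolution of singularities of $\Xi$ and let $f\colon Y\ra P$ be the induced morphism. We prove both predictions for $Y$, in every dimension.

\begin{theoremx}[=Theorem \ref{thm:main}]
\textup{(1)} The map $f_*\colon \CH_0(Y)\ra\CH_0(P)/F^p$ is an isomorphism.

\textup{(2)} For every $i$ we have $H^i(Y)=f^*H^i(P)+N^1H^i(Y)$, and the kernel of $f_*\colon H^i(Y)\ra H^{i+2}(P)$ lies in $N^1H^i(Y)$.

\textup{(3)} The generalized Hodge conjecture in coniveau one holds for $Y$ whenever it holds for $P$. In particular, it holds for $Y$ if the cover is very general.
\end{theoremx}

By specialization, $\CH_0(\Theta)\simeq\CH_0(A)/F^p$ for every ppav in the closure of the Prym locus, and hence for every ppav of dimension at most $5$ (Corollary \ref{cor:limit}). This also gives a proof of the coniveau statements of \cite{IS95} and \cite{ITW17} that involves no computation of an Abel--Jacobi map.

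For a general cover we can say which varieties carry the cohomology that does not come from $P$. Let $G^1_k$ be the variety of pencils of degree $k$ on $C$, and let $\eta$ denote the rank one local system that the double cover induces on it.

\begin{theoremx}[=Theorem \ref{thm:motive}(2)]
For a general cover, the intersection cohomology $\IH^{p-1}(\Xi)$ is isomorphic as a Hodge structure to
\begin{multline*}
\bigoplus_{j\ge 0}H^{p-1-4j}(P)(-2j)\ \oplus\ H^{p-3}(G^1_p,\eta)^+(-1)\\
\oplus\ \bigoplus_{k<p}H^{2k-p-3}(G^1_k,\eta)(k-p-1),
\end{multline*}
where the superscript $+$ denotes the invariants of an algebraic involution.
\end{theoremx}

This formula comes from a decomposition of Chow motives. It yields the generalized Hodge conjecture in coniveau two on one of the two eigenspaces of the involution $-1$ (Corollary \ref{cor:two}). We do not prove the conjecture in higher coniveau in general, and the method does not reach the general ppav of dimension $\ge 6$, which is not a Prym variety.

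The argument rests on Lemma \ref{lem:key}. The divisors on $\tC$ that lie over canonical divisors of $C$ form two varieties $X^+$ and $X^-$, the special subvarieties of \cite{We81} and \cite{B82}. The first is birational to $\Xi\times\bP^1$ and the second maps onto $P$. Both are covers of the canonical system, and the two permutation representations of the monodromy group agree except for one constituent. Decomposing zero-cycles accordingly reduces the theorem to a statement about $P$. The idea of computing $\CH_0$ from the quotients by subgroups of a finite group goes back to \cite{IM79}, and the splitting of a cover of a symmetric product over the canonical system was used to construct cycles in \cite{Sch88}.

All varieties are complex, and cohomology and motives have rational coefficients unless stated otherwise.

\section{Zero-cycles}

For a smooth quasi-projective variety $V$, not necessarily connected, put $B(V):=\CH_0(\bar V)$, where $\bar V$ is a smooth projective compactification of $V$.

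\begin{proposition}[Birational invariance]\label{pro:B}
\textup{(1)} The space $B(V)$ is spanned by the points of $V$, and the relations among them do not depend on $\bar V$. Every morphism $\phi\colon V\ra V'$ induces a map $\phi_*\colon B(V)\ra B(V')$ with $\phi_*[v]=[\phi(v)]$.

\textup{(2)} If $\phi$ is a dense open immersion or the projectivization of a vector bundle, then $\phi_*$ is an isomorphism.

\textup{(3)} If a finite group $G$ acts freely on $V$, then $B(V)^G\ra B(V/G)$ is an isomorphism.
\end{proposition}

\begin{proof}
This is standard, cf. \cite[Ex.16.1.11]{Fu98}. Every zero-cycle on $\bar V$ can be moved into $V$. A closed subscheme $\Gamma\subset V\times V'$ that is finite \'etale over $V$ is closed in $V\times\bar V'$. Hence its closure is a correspondence from $\bar V$ to $\bar V'$ that sends $[v]$ to the class of the fiber $\Gamma_v$ for all $v\in V$. Taking for $\Gamma$ the diagonal or a graph gives (1), and (2) follows. In (3), the transposed graph of $V\ra V/G$, divided by $|G|$, induces the inverse map.
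\end{proof}

Let $\pi\colon\tC\ra C$ be as in the introduction, let $\sigma$ be the covering involution, and put $n:=2p=\deg\omega_C$. We need the following facts from \cite{Mu71} and \cite{Mu74}. The line bundles on $\tC$ with norm $\omega_C$ form two torsors $P^+$ and $P^-$ under $P=(1-\sigma)\Pic^0(\tC)$, according as $h^0$ is even or odd. Twisting by $\cO(\sigma x-x)$ exchanges $P^+$ and $P^-$. The reduced locus $\{L\in P^+\,|\,h^0(L)>0\}$ is a translate of $\Xi$.

Since $\sigma$ acts on $P$ by $-1$, it has fixed points on $P^+$. We take any one of them as origin. This identifies $P^+$ with $P$ and the above locus with a symmetric theta divisor $\Xi$. Define morphisms $\psi\colon\tC\ra P$ and $\mu\colon P^\pm\ra P$ by
$$\psi(x):=\cO(2x-2\sigma x),\qquad \mu(L):=(L\otimes\sigma^*L^{-1})^{\otimes 2}.$$
Then $\psi(\sigma x)=-\psi(x)$, the map $\mu$ is surjective on each of $P^\pm$, and on $P^+=P$ it is multiplication by $4$.

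Recall that $a\mapsto\log[a]$ is a homomorphism $P\ra\CH_0(P)_{(1)}$ and that $[a]=\exp(\log[a])$ in the Pontryagin ring. For $x\in\tC$ put
$$\ell(x):=\log[\psi(x)],\qquad \langle x\rangle:=\tfrac12([x]-[\sigma x])\in\CH_0(\tC).$$
Let $\lambda_k\colon\CH_0(\tC^k)\ra\CH_0(P)_{(k)}$ be the push-forward by $(x_i)\mapsto\sum\psi(x_i)$ followed by the projection to degree $k$. Since $\psi_*\langle x\rangle=\sinh\ell(x)$, we have
\begin{equation}\label{eq:lambda}
\lambda_k(\langle x_1\rangle\times\cdots\times\langle x_k\rangle)=\ell(x_1)*\cdots*\ell(x_k).
\end{equation}
Let $R_k\subset\CH_0(\tC^k)$ be the space of $S_k$-invariant classes that change sign when $\sigma$ is applied to any one factor. The next lemma is the zero-cycle case of the description of the motive of an abelian variety in \cite{Ku94}; we give a direct proof.

\begin{lemma}\label{lem:Rk}
The map $\lambda_k\colon R_k\ra\CH_0(P)_{(k)}$ is an isomorphism for all $k\ge 0$.
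\end{lemma}

\begin{proof}
The space $R_k$ is spanned by the classes
$$r(x_1,\ldots,x_k):=\frac1{k!}\sum_{\tau\in S_k}\langle x_{\tau(1)}\rangle\times\cdots\times\langle x_{\tau(k)}\rangle,$$
and $\lambda_k$ sends $r(x_1,\ldots,x_k)$ to $\ell(x_1)*\cdots*\ell(x_k)$. The classes $(\log[a])^{*k}$ span $\CH_0(P)_{(k)}$, and $\psi(\tC)$ generates the group $P$. Hence $\lambda_k$ is surjective.

For $a\in P\subset\Pic^0(\tC)$ let $c(a)\in\CH_0(\tC)$ be its first Chern class. The product of the $k$ pull-backs of a Poincar\'e divisor class to $P\times\tC^k$ is a correspondence $\Phi$ with $\Phi_*[a]=c(a)^{\times k}$. Since $\Phi_*[ma]=m^k\Phi_*[a]$, the map $\Phi_*$ vanishes on $\CH_0(P)_{(s)}$ for $s\ne k$. Now $\ell(x_1)*\cdots*\ell(x_k)$ is congruent modulo $F^{k+1}$ to the Pontryagin product of the classes $[\psi(x_i)]-[0]$, and $c(\psi(x))=4\langle x\rangle$. Therefore
\begin{align*}
\Phi_*\big(\ell(x_1)*\cdots*\ell(x_k)\big)&=\sum_{J\subset\{1,\ldots,k\}}(-1)^{k-|J|}\Big(\sum_{j\in J}4\langle x_j\rangle\Big)^{\times k}\\
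&=4^k\,k!\;r(x_1,\ldots,x_k).
\end{align*}
Thus $\Phi_*\lambda_k$ is a non-zero scalar on $R_k$, and $\lambda_k$ is injective.
\end{proof}

Let $W_k:=(\Z/2)^k\rtimes S_k$ be the Weyl group of type $B_k$. Put $W:=W_n$ and denote its sign changes by $\sigma_1,\ldots,\sigma_n$. We regard $W_k\times W_{n-k}$ as a subgroup of $W$, the second factor acting on the last $n-k$ indices. For $I\subset\{1,\ldots,n\}$ the elements
$$e_I:=\prod_{i\in I}\frac{1-\sigma_i}{2}\prod_{i\notin I}\frac{1+\sigma_i}{2}\in\Q[W]$$
are orthogonal idempotents with sum $1$, and the elements $e_k:=\sum_{|I|=k}e_I$ are central. We write $[k]:=\{1,\ldots,k\}$.

\begin{lemma}\label{lem:rep}
Let $M$ be a $\Q[W]$-module, and let $\eps$ be an involution of $M$ that commutes with $S_n$ and anticommutes with each $\sigma_i$. Let $M^\pm$ be its eigenspaces and put $M_k:=e_kM^{S_n}$.

\textup{(1)} The idempotent $e_{[k]}$ maps $M_k$ isomorphically onto the space of vectors that are fixed by $S_k\times W_{n-k}$ and on which $\sigma_1,\ldots,\sigma_k$ act by $-1$.

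\textup{(2)} We have $\eps M_k=M_{n-k}$. The maps $1\pm\eps$ are injective on $M_k$ for $k<p$, and with $M_p^\pm:=M_p\cap M^\pm$ we have
$$(M^\pm)^{S_n}=\bigoplus_{k<p}(1\pm\eps)M_k\ \oplus\ M_p^\pm .$$
\end{lemma}

\begin{proof}
The group $S_n$ permutes the summands $e_IM$ with $|I|=k$ transitively, and the stabilizer of $[k]$ is $S_k\times S_{n-k}$. So $e_{[k]}$ maps $M_k$ isomorphically onto $(e_{[k]}M)^{S_k\times S_{n-k}}$, which is (1). If $I^c$ is the complement of $I$, then $\eps e_I=e_{I^c}\eps$. Together with $M^{S_n}=\bigoplus_{k=0}^nM_k$ and $n=2p$, this gives (2).
\end{proof}

Let $U\subset|\omega_C|\simeq\bP^p$ be the open set of reduced canonical divisors any $p$ of whose points are linearly independent on the canonical curve. It is non-empty by the general position theorem, \cite[p.109]{ACGH85}. Define
\begin{align*}
X&:=\{D\in\tC^{(n)}\,|\,\pi_*D\in|\omega_C|\},\\
Z&:=\{(x_1,\ldots,x_n)\in\tC^n\,|\,\pi(x_1)+\cdots+\pi(x_n)\in U\}.
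\end{align*}
The group $W$ acts freely on $Z$ with quotient $U$, the element $\sigma_i$ acting by $\sigma$ on the $i^{\rm th}$ coordinate. In particular $Z$ is smooth. Since $X\ra|\omega_C|$ is finite and flat, $Z/S_n$ is dense in $X$. The parity of $h^0$ gives decompositions $X=X^+\sqcup X^-$ and $Z=Z^+\sqcup Z^-$, and each $\sigma_i$ exchanges $Z^+$ and $Z^-$. Hence Lemma \ref{lem:rep} applies to $H_0(Z)$ and to $B(Z)$, with $\eps$ acting by $\pm1$ on the part supported on $Z^\pm$. The Abel map sends $X^+$ onto $\Xi$. It sends $X^-$ onto $P^-$, because a line bundle with odd $h^0$ has a section.

\begin{lemma}\label{lem:geom}
\textup{(1)} For $k\le p$, the projection $q\colon Z\ra\tC^k$ to the first $k$ factors induces a $W_k$-equivariant isomorphism $B(Z)^{W_{n-k}}\simeq\CH_0(\tC^k)$.

\textup{(2)} The varieties $X^+$ and $\Xi$ are irreducible, and the Abel map induces an isomorphism $B(Z^+)^{S_n}\simeq\CH_0(Y)$.
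\end{lemma}

\begin{proof}
(1) The quotient $Z/W_{n-k}$ parametrizes tuples $(x_1,\ldots,x_k,H)$ with $H\in U$ and $\sum\pi(x_i)\le H$. Over the open subset of $\tC^k$ where $\sum\pi(x_i)$ imposes independent conditions on $|\omega_C|$, the linear systems $|\omega_C(-\sum\pi(x_i))|$ form a $\bP^{p-k}$-bundle. By the choice of $U$, the variety $Z/W_{n-k}$ is a non-empty open subset of this bundle. Now apply Proposition \ref{pro:B}.

(2) Take $M=H_0(Z)$ in Lemma \ref{lem:rep}. We have just seen that $Z/W_{n-k}$ is connected for $k\le p$, so $M_0=\Q$ and $M_k=0$ for $1\le k\le p$. Hence $Z^+/S_n$ is connected, and $X^+$ and $\Xi$ are irreducible. They have dimensions $p$ and $p-1$, and the fibers of $X^+\ra\Xi$ are complete linear systems. So $X^+$ is the projectivization of a vector bundle of rank $2$ over a dense open subset of $\Xi$, and Proposition \ref{pro:B} applies again.
\end{proof}

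From now on $M:=B(Z)$. Consider the $S_n$-invariant morphism
$$u\colon Z\ra P,\qquad u(x_1,\ldots,x_n):=\sum_i\psi(x_i)=\mu\big(\cO(x_1+\cdots+x_n)\big).$$

\begin{lemma}\label{lem:key}
The map $u_*\colon B(Z^+)^{S_n}\ra\CH_0(P)/F^p$ is an isomorphism.
\end{lemma}

\begin{proof}
We claim that $u_*M_k\subset F^k$ for all $k$, and that
\begin{equation}\label{eq:graded}
u_*\colon M_k\ra F^k/F^{k+1}\quad\text{is an isomorphism for }k\le p.
\end{equation}
Let us first deduce the lemma. Since $F^{p+1}=0$, the map $u_*$ vanishes on $M_k$ for $k>p$. Hence $u_*(1\pm\eps)m=u_*m$ for $m\in M_k$ with $k<p$. By \eqref{eq:graded}, for either choice of sign we obtain an isomorphism
\begin{equation}\label{eq:low}
u_*\colon\bigoplus_{k<p}(1\pm\eps)M_k\ \xrightarrow{\ \sim\ }\ \CH_0(P)/F^p.
\end{equation}
By Lemma \ref{lem:rep}(2) it remains to show that $M_p^+=0$, and for this we use the other component. Since $X^-\ra P^-$ and $\mu$ are surjective, $u\colon Z^-\ra P$ is dominant. So $u_*$ maps $B(Z^-)^{S_n}$ onto $\CH_0(P)$. By \eqref{eq:low} and Lemma \ref{lem:rep}(2), an element of $B(Z^-)^{S_n}$ with image in $F^p$ lies in $M_p^-$. Therefore $u_*M_p^-=F^p$. But \eqref{eq:graded} says that $u_*\colon M_p^+\oplus M_p^-\ra F^p$ is an isomorphism. Hence $M_p^+=0$.

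We now prove the claim. For a point $x=(x_1,\ldots,x_n)$ of $Z$, the relation $\psi\circ\sigma=-\psi$ gives
$$u_*e_I[x]=\prod_{i\in I}\sinh\ell(x_i)\,*\,\prod_{i\notin I}\cosh\ell(x_i),$$
with all products taken in the Pontryagin ring. This class lies in $F^{|I|}$ and is congruent to $\prod_{i\in I}\ell(x_i)$ modulo $F^{|I|+1}$. As points span $M$, we get $u_*M_k\subset F^k$.

Let $k\le p$. We have $q_*e_{[k]}[x]=\langle x_1\rangle\times\cdots\times\langle x_k\rangle$, so \eqref{eq:lambda} shows that $u_*\equiv\lambda_kq_*$ modulo $F^{k+1}$ on $e_{[k]}M$. Since $u$ is $S_n$-invariant, for $m\in M_k$ we find
$$u_*m=\binom nk u_*e_{[k]}m\equiv\binom nk\lambda_kq_*e_{[k]}m\pmod{F^{k+1}}.$$
By Lemmas \ref{lem:rep}(1) and \ref{lem:geom}(1), the map $q_*e_{[k]}$ is an isomorphism from $M_k$ onto $R_k$. So \eqref{eq:graded} follows from Lemma \ref{lem:Rk}.
\end{proof}

\begin{theorem}\label{thm:main}
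\textup{(1)} The map $f_*\colon \CH_0(Y)\ra\CH_0(P)/F^p$ is an isomorphism.

\textup{(2)} For every $i$ we have $H^i(Y)=f^*H^i(P)+N^1H^i(Y)$, and the kernel of $f_*\colon H^i(Y)\ra H^{i+2}(P)$ lies in $N^1H^i(Y)$.

\textup{(3)} The generalized Hodge conjecture in coniveau one holds for $Y$ whenever it holds for $P$. In particular, it holds for $Y$ if the cover is very general.
\end{theorem}

\begin{proof}
(1) Under the isomorphism of Lemma \ref{lem:geom}(2), the map $u_*$ becomes $4_*f_*$. Since $4_*$ is a graded automorphism of $\CH_0(P)$, the assertion follows from Lemma \ref{lem:key}.

(2) Let $\theta$ and $\theta_a$ be the classes of $\Xi$ and $\Xi+a$. Let $\delta\in\CH^1(P\times P)$ be the pull-back of $\theta$ by $(a,b)\mapsto b-a$, minus $\pr_2^*\theta$. It restricts to $\theta_a-\theta$ on $\{a\}\times P$. Put
$$\Gamma:=\frac1{p!}\sum_{s=0}^{p-1}\binom ps\,\pr_2^*\theta^{p-1-s}\cdot\delta^s\ \in\ \CH^{p-1}(P\times P).$$
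Since $\theta$ is symmetric, $\theta^p$ lies in $\CH_0(P)_{(0)}=\Q[0]$. Hence $\theta^p=p!\,[0]$ and $\theta_a^p=p!\,[a]$. Since $\theta_a-\theta$ is antisymmetric, $(\theta_a-\theta)^p\in F^p$. The binomial formula now gives
\begin{equation}\label{eq:binom}
\theta\cdot\Gamma_*[a]=\frac{\theta_a^p-(\theta_a-\theta)^p}{p!}\equiv[a]\pmod{F^p}.
\end{equation}
As $f_*f^*$ is multiplication by $\theta$, part (1) shows that for all $y\in Y$
\begin{equation}\label{eq:point}
[y]=f^*\Gamma_*[f(y)]\quad\text{in }\CH_0(Y).
\end{equation}
In other words, the cycle $\Delta_Y-(f\times f)^*\Gamma$ restricts to zero on every fiber $\{y\}\times Y$. By \cite{BS83} (see also \cite[Thm.10.19]{V03}), it is rationally equivalent to a cycle supported on $D\times Y$ for some divisor $D\subset Y$. Letting it act on cohomology from the second factor to the first, we obtain
\begin{equation}\label{eq:coh}
\xi-f^*\Gamma^*f_*\xi\in N^1H^i(Y)\quad\text{for all }\xi\in H^i(Y).
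\end{equation}
Both assertions of (2) follow.

(3) Let $V\subset H^i(Y)$ be a sub-Hodge structure with $V^{i,0}=0$. The same then holds for $V':=\Gamma^*f_*V\subset H^i(P)$, so by hypothesis $V'$ is supported on a divisor of $P$. Translations act trivially on cohomology, so we may assume that this divisor does not contain $\Xi$. Then $f^*V'\subset N^1H^i(Y)$, and \eqref{eq:coh} gives $V\subset N^1H^i(Y)$.

For a very general cover the Hodge group of $P$ is the full symplectic group, \cite{BP02}. The summands of the Lefschetz decomposition of $H^i(P)$ are then irreducible and pairwise non-isomorphic. So a sub-Hodge structure of Hodge coniveau $\ge c$ lies in $\theta^c\cup H^{i-2c}(P)$, and $P$ satisfies the generalized Hodge conjecture in every coniveau.
\end{proof}

\begin{corollary}\label{cor:limit}
Let $(A,\Theta)$ lie in the closure of the locus of Prym varieties of dimension $p$; for instance, let it be any ppav of dimension $p\le 5$. Then $\CH_0(\Theta)\ra\CH_0(A)/F^p$ is an isomorphism. If $\Theta$ is smooth, its primal cohomology lies in $N^1H^{p-1}(\Theta)$.
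\end{corollary}

\begin{proof}
Prym varieties are dense in the moduli space for $p\le 5$, see \cite{B77}. Let $\iota\colon\Theta\ra A$ be the inclusion and let $\iota^*$ be intersection with the Cartier divisor $\Theta$. The cycle $\Gamma$ and formula \eqref{eq:binom} make sense on any ppav. We claim that
\begin{equation}\label{eq:limit}
[a]=\iota^*\Gamma_*[a]\quad\text{in }\CH_0(\Theta)\text{ for all }a\in\Theta.
\end{equation}
For the Prym varieties of Theorem \ref{thm:main}, this is the push-forward of \eqref{eq:point} to $\Xi$. In general, choose a family of ppav's with a relative symmetric theta divisor $\Theta_T$ over a smooth connected curve $T$, such that one fiber is $(A,\Theta)$ and the general fiber is such a Prym variety. After a base change, $a$ extends to a section of $\Theta_T$.

The difference of the two sides of \eqref{eq:limit}, formed in the family, is a class $z\in\CH_1(\Theta_T)$ that restricts to zero on the general fiber. Hence $z$ vanishes on the generic fiber and is supported on finitely many fibers. Since fibers have trivial normal bundle, $z$ restricts to zero on every fiber. This proves \eqref{eq:limit}.

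The class $\Gamma_*[ma]$ is a polynomial in $m$ of degree less than $p$, so $\Gamma_*F^p=0$. By \eqref{eq:binom} and \eqref{eq:limit}, the map $\iota^*\Gamma_*$ is then inverse to $\iota_*\colon\CH_0(\Theta)\ra\CH_0(A)/F^p$. If $\Theta$ is smooth, \eqref{eq:limit} implies \eqref{eq:coh} for $Y=\Theta$ as before.
\end{proof}

\begin{corollary}\label{cor:integral}
In the situation of Theorem \ref{thm:main}, the map $f_*$ is injective on Chow groups of zero-cycles with integer coefficients. The same holds for the inclusion of a smooth theta divisor as in Corollary \ref{cor:limit}.
\end{corollary}

\begin{proof}
The kernel is torsion. By Roitman's theorem \cite{Ro80} it suffices to show that $\Alb(Y)\ra P$ is an isomorphism. This map is surjective, and $H^1(Y)=f^*H^1(P)$ by \eqref{eq:coh}, so it is an isogeny. The divisor $\Xi$ is normal by \cite{EL97}. Its preimage in a connected \'etale cover of $P$ is normal and ample, hence irreducible. So no non-trivial connected \'etale cover of $P$ acquires a section over $Y$, and the isogeny has degree one. The proof for a smooth theta divisor is the same.
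\end{proof}

\begin{remark}\label{rem:curves}
Injectivity can fail for cycles of positive dimension. Embed the plane quartic $E\colon y^3=x^4+1$ in its Jacobian, which is a Prym variety, by means of its hyperflex at infinity. The curves $E$ and $-E$ lie on the smooth theta divisor $E^{(2)}$. Their classes there are distinct, since $E^2=1$ and $E\cdot(-E)=2$. Their classes in the rational Chow group of the Jacobian agree, see \cite{LS24}.
\end{remark}

\section{Brill--Noether varieties}

In this section $C$ satisfies the Gieseker--Petri condition. Thus the locus of divisors $D\in C^{(k)}$ with $h^0(D)>i$ is empty or of the expected codimension, and $G^1_k$ is empty or smooth of dimension $2k-p-3$, see \cite[Ch.V]{ACGH85}.

The cover $\pi$ determines an \'etale double cover of each $\Pic^k(C)$. Given a smooth projective variety $V$ over $\Pic^k(C)$, let $\fh(V,\eta)$ be the anti-invariant summand of the Chow motive of the induced double cover of $V$. Its cohomology is $H^*(V,\eta)$. We write $\bL$ for the Lefschetz motive. For $k\ge 1$ the induced cover of $C^{(k)}$ is the quotient of $\tC^k$ by the kernel of the character of $W_k$ that is $-1$ on each $\sigma_i$ and trivial on $S_k$. Hence by \cite{Ku94} we have
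\begin{equation}\label{eq:sym}
\fh(C^{(k)},\eta)\simeq\Sym^k\fh^1(P)\simeq\fh^k(P).
\end{equation}
For $0\le k\le p$ consider the following scheme over $\Pic^k(C)$:
$$I_k:=\{(D,D')\in C^{(k)}\times C^{(n-k)}\,|\,D+D'\in|\omega_C|\}.$$

\begin{lemma}\label{lem:smooth}
The schemes $X$ and $I_k$ are smooth of dimension $p$.
\end{lemma}

\begin{proof}
For $X$ this is the criterion of \cite{We81}. Both schemes are finite and flat over $|\omega_C|$, and both are fibers of a morphism from a smooth $n$-fold to $\Pic^n(C)$. So the tangent space at a point has dimension $p-1+\dim K$, where $K\subset H^0(\omega_C)$ is the kernel of the codifferential.

At $D\in X$, the space $K$ consists of the forms whose pull-back vanishes on $D$. Let $E$ be the largest effective divisor on $C$ with $\pi^*E\le D$. At $(D,D')\in I_k$, the space $K$ consists of the forms that vanish on $D$ and on $D'$. Let $E$ be the largest divisor contained in both. In each case, if $H$ is the corresponding canonical divisor, then $2E\le H$ and $K=H^0(\omega_C(E-H))\simeq H^0(\cO(E))$.

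Let $w$ be a non-zero section of $\omega_C(-2E)$. If $s,t\in H^0(\cO(E))$ were independent, then $s\otimes tw-t\otimes sw$ would be a non-zero element in the kernel of the Petri map. Hence $\dim K=1$.
\end{proof}

\begin{lemma}\label{lem:Ik}
For $0\le k\le p$ there is an isomorphism of Chow motives
$$\fh(I_k,\eta)\simeq\big(\fh^k(P)\otimes\fh(\bP^{p-k})\big)\oplus\big(\fh(G^1_k,\eta)\otimes\fh(\bP^1)\otimes\bL^{p+1-k}\big).$$
Moreover, $H^i(G^1_k,\eta)=0$ for $i\ne 2k-p-3$.
\end{lemma}

\begin{proof}
We use Jiang's projectivization formula \cite{J23}. Let $\cG$ be a coherent sheaf of rank $r$ and homological dimension $\le 1$ on a smooth projective variety $V$. Assume that the locus where $\cG$ has rank $\ge r+i$ is empty or of codimension $i(r+i)$ for every $i\ge1$, and that $\bP(\cG)$ and $\bP(\mathcal{E}xt^1(\cG,\cO))$ are smooth. Then
$$\fh(\bP(\cG))\simeq\big(\fh(V)\otimes\fh(\bP^{r-1})\big)\oplus\big(\fh(\bP(\mathcal{E}xt^1(\cG,\cO)))\otimes\bL^r\big).$$
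The isomorphism is given by powers of $c_1(\cO(1))$ and by the fiber product over $V$, so it commutes with automorphisms of $(V,\cG)$.

On $C^{(k)}$, let $\cG$ be the cokernel of the map of vector bundles with fibers $H^0(\cO_D(D))\ra H^1(\cO_C)$. It has rank $r=p+1-k$ and its fiber at $D$ is $H^0(\omega_C(-D))^*$. Thus $\bP(\cG)=I_k$, and the degeneracy loci have the required codimensions. The variety $\bP(\mathcal{E}xt^1(\cG,\cO))$ parametrizes a divisor $D$ together with a pencil containing it, so it is the tautological $\bP^1$-bundle over $G^1_k$. Apply the formula on the double cover of $C^{(k)}$, take anti-invariant parts, and use \eqref{eq:sym}. This gives the first assertion.

For the second we use \cite{FL81}. The variety $G^1_k$ parametrizes two-dimensional subspaces in the kernel of a map of vector bundles $\mathcal{E}\ra\mathcal{F}$ on $\Pic^k(C)$, with $\mathcal{E}^*\otimes\mathcal{F}$ ample. For such a map it is shown in \cite[\S 1]{FL81} that restriction from the Grassmann bundle of $\mathcal{E}$ to this variety is bijective on cohomology in degrees below its expected dimension. Ampleness is preserved by pull-back to the double cover of $\Pic^k(C)$. The deck transformation is a translation, so it acts trivially on the cohomology of the Grassmann bundle. Hence $H^i(G^1_k,\eta)=0$ for $i<2k-p-3$, and Poincar\'e duality gives the remaining degrees.
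\end{proof}

\begin{lemma}\label{lem:IH}
For a general cover there are isomorphisms of Hodge structures $H^i(X^+)\simeq\IH^i(\Xi)\oplus\IH^{i-2}(\Xi)(-1)$.
\end{lemma}

\begin{proof}
By \cite{We85}, for a general cover the Prym--Petri map from $\bigwedge^2H^0(L)$ to the cotangent space of $P$ is injective for all $L\in P^\pm$. Moreover, the locus $\Xi_m\subset P^+$ where $h^0=2m$ is empty or smooth of codimension $m(2m-1)$. The Abel map $\alpha\colon X^+\ra\Xi$ has fiber $\bP^{2m-1}$ over $\Xi_m$, and it is a $\bP^1$-bundle over the open set $\Xi_1$. By Lemma \ref{lem:smooth} and the decomposition theorem for Hodge modules \cite{Sa88},
$$R\alpha_*\Q[p]\simeq\IC_\Xi[1]\oplus\IC_\Xi(-1)[-1]\oplus\mathcal{R},$$
where $\mathcal{R}$ is a sum of shifted simple objects and vanishes on $\Xi_1$. We must show that $\mathcal{R}=0$.

At a point of $\Xi_2$ the tangent cone of $\Xi$ is defined by the Pfaffian of the $4\times4$ skew-symmetric Prym--Petri matrix, see \cite[\S 6]{Mu74}. This is a quadric of rank $6$. Since $\Xi$ is singular along $\Xi_2$, which has codimension $6$ in $P$, the Morse lemma with parameters shows that $\Xi$ is locally the product of a smooth germ and the cone over a smooth four-dimensional quadric. The stalk of $\IC_\Xi[1-p]$ is therefore the primitive cohomology of this quadric, which has dimension one in degrees $0$ and $4$. So the first two summands account for all of $H^*(\bP^3)$, and $\mathcal{R}$ vanishes on $\Xi_2$.

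Suppose that $\mathcal{R}\ne0$. By Verdier duality it has a summand $\IC_S(\mathcal{L})[-j]$ with $S$ irreducible and $j\ge0$. A general point of $S$ lies in $\Xi_m$ for some $m\ge3$. The fiber $\bP^{2m-1}$ over this point then has non-zero cohomology in degree
$$p-\dim S+j\ \ge\ m(2m-1)\ >\ 4m-2,$$
which is impossible.
\end{proof}

\begin{theorem}\label{thm:motive}
\textup{(1)} There is an involution of $\fh(I_p,\eta)$, with invariant part $\fh(I_p,\eta)^+$, such that
$$\fh(X^+)\simeq\bigoplus_{k<p}\fh(I_k,\eta)\ \oplus\ \fh(I_p,\eta)^+.$$
The involution of $X^+$ induced by $\sigma$, which lifts $-1$ on $\Xi$, acts on the $k^{\rm th}$ summand by $(-1)^k$.

\textup{(2)} For a general cover, $\IH^i(\Xi)\simeq\bigoplus_{j\ge0}H^{i-4j}(P)(-2j)$ for $i<p-1$, and $\IH^{p-1}(\Xi)$ is isomorphic as a Hodge structure to
\begin{multline*}
\bigoplus_{j\ge 0}H^{p-1-4j}(P)(-2j)\ \oplus\ H^{p-3}(G^1_p,\eta)^+(-1)\\
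\oplus\ \bigoplus_{k<p}H^{2k-p-3}(G^1_k,\eta)(k-p-1).
\end{multline*}
Here $+$ refers to the involution in \textup{(1)}, acting on $H^{p-1}(I_p,\eta)\simeq H^{p-3}(G^1_p,\eta)(-1)$.
\end{theorem}

\begin{proof}
(1) Let $\bar Z\subset\tC^n$ be the preimage of $|\omega_C|$. It is projective of pure dimension $p$, possibly singular, and it splits by parity as $\bar Z^+\sqcup\bar Z^-$. For a smooth projective variety $T$ put $M(T):=\CH_*(\bar Z\times T)$. The group $W$ and the parity involution $\eps$ act on $M(T)$ as in Lemma \ref{lem:rep}, and they commute with the action of correspondences in $T$. For a subgroup $G\subset W$, push-forward identifies $M(T)^G$ with $\CH_*((\bar Z/G)\times T)$, see \cite[Ex.1.7.6]{Fu98}.

In particular $(M(T)^+)^{S_n}\simeq\CH_*(X^+\times T)$. Furthermore, $\bar Z/(W_k\times W_{n-k})=I_k$. So Lemma \ref{lem:rep}(1), together with the description of the double cover of $C^{(k)}$, identifies $M(T)_k$ with the Chow group of $\fh(I_k,\eta)\otimes\fh(T)$. These identifications, and the decomposition in Lemma \ref{lem:rep}(2), preserve the grading and are functorial in $T$. The varieties $X^+$ and $I_k$ are smooth by Lemma \ref{lem:smooth}. Hence Manin's identity principle shows that $\eps$ induces an involution of $\fh(I_p,\eta)$, and it gives the stated isomorphism. Finally, $\sigma$ acts through $\sigma_1\cdots\sigma_n$, which is $(-1)^k$ on the image of $e_k$.

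(2) By Lemma \ref{lem:Ik}, the cohomology of $G^1_k$ contributes to $H^*(I_k,\eta)$ only in degrees $p-1$ and $p+1$, and $\fh^p(P)$ contributes only in degree $p$. So for $i<p-1$ part (1) gives
$$H^i(X^+)\simeq\bigoplus_{j\ge0}H^{i-2j}(P)(-j).$$
For $i=p-1$ the same holds after adding the terms of the statement that involve $G^1_k$ and $G^1_p$. Since polarizable Hodge structures are semisimple, the result follows from Lemma \ref{lem:IH} by induction on $i$.
\end{proof}

\begin{corollary}\label{cor:two}
For a very general cover, the generalized Hodge conjecture in coniveau two holds for all sub-Hodge structures of $H^*(X^+)$ on which $\sigma$ acts by $(-1)^{p-1}$.
\end{corollary}

\begin{proof}
This eigenspace is the cohomology of the sum of the motives $\fh(I_k,\eta)$ with $k\le p-1$ and $k\equiv p-1 \pmod 2$. Algebraic correspondences respect the coniveau filtration, so it suffices to treat the projections of a given sub-Hodge structure to the summands in Lemma \ref{lem:Ik}. A summand involving $G^1_k$ is divisible by $\bL^2$, so its cohomology lies in $N^2$. The other summands are twists of $\fh^k(P)$, and $P$ satisfies the generalized Hodge conjecture by the proof of Theorem \ref{thm:main}(3).
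\end{proof}

\begin{remark}
For $p=5$ the divisor $\Xi$ is smooth, $G^1_4$ consists of five points and $G^1_5$ is a surface. Theorem \ref{thm:motive} identifies the primal cohomology with $\Q(-2)^{6}\oplus H^2(G^1_5,\eta)^+(-1)$. The summands have ranks $6$ and $72$. The first is the invariant part studied in \cite{CDI19}, and the double cover of $G^1_5$ is the surface over which the family of curves in \cite{ITW17} is constructed.
\end{remark}

\begin{thebibliography}{ACGH85}

\bibitem[ACGH85]{ACGH85} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, \emph{Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem[Ba16]{Ba16} K. Banerjee, \emph{Theta divisors of abelian varieties and push-forward homomorphism at the level of Chow groups}, arXiv:1609.03636.

\bibitem[Ba21]{Ba21} K. Banerjee, \emph{Zero cycles on Prym varieties}, arXiv:2112.15191.

\bibitem[B77]{B77} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977), 149--196.

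\bibitem[B82]{B82} A. Beauville, \emph{Sous-vari\'et\'es sp\'eciales des vari\'et\'es de Prym}, Compositio Math. 45 (1982), 357--383.

\bibitem[B86]{B86} A. Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. 273 (1986), 647--651.

\bibitem[BP02]{BP02} I. Biswas, K. Paranjape, \emph{The Hodge conjecture for general Prym varieties}, J. Algebraic Geom. 11 (2002), 33--39.

\bibitem[Bl76]{Bl76} S. Bloch, \emph{Some elementary theorems about algebraic cycles on abelian varieties}, Invent. Math. 37 (1976), 215--228.

\bibitem[BS83]{BS83} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem[Co75]{Co75} A. Collino, \emph{The rational equivalence ring of symmetric products of curves}, Illinois J. Math. 19 (1975), 567--583.

\bibitem[CDI19]{CDI19} J. Conder, E. Dewey, E. Izadi, \emph{Surfaces generating the even primal cohomology of an abelian fivefold}, arXiv:1912.10581.

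\bibitem[Di16]{Di16} H. Diaz, \emph{The motive of a smooth theta divisor}, arXiv:1603.04345.

\bibitem[EL97]{EL97} L. Ein, R. Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997), 243--258.

\bibitem[Fu98]{Fu98} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[FL81]{FL81} W. Fulton, R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981), 271--283.

\bibitem[IM79]{IM79} H. Inose, M. Mizukami, \emph{Rational equivalence of $0$-cycles on some surfaces of general type with $p_g=0$}, Math. Ann. 244 (1979), 205--217.

\bibitem[IS95]{IS95} E. Izadi, D. van Straten, \emph{The intermediate Jacobians of the theta divisors of four-dimensional principally polarized abelian varieties}, J. Algebraic Geom. 4 (1995), 557--590.

\bibitem[ITW17]{ITW17} E. Izadi, Cs. Tam\'as, J. Wang, \emph{The primitive cohomology of the theta divisor of an abelian fivefold}, J. Algebraic Geom. 26 (2017), 107--175.

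\bibitem[IW15]{IW15} E. Izadi, J. Wang, \emph{The primitive cohomology of theta divisors}, in: Hodge theory and classical algebraic geometry, Contemp. Math. 647, 2015; arXiv:1410.5868.

\bibitem[J23]{J23} Q. Jiang, \emph{On the Chow theory of projectivizations}, J. Inst. Math. Jussieu 22 (2023); arXiv:1910.06730.

\bibitem[Ku94]{Ku94} K. K\"unnemann, \emph{On the Chow motive of an abelian scheme}, in: Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994, 189--205.

\bibitem[LS24]{LS24} J. Laga, A. Shnidman, \emph{Vanishing criteria for Ceresa cycles}, preprint, 2024.

\bibitem[Mu71]{Mu71} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. (4) 4 (1971), 181--192.

\bibitem[Mu74]{Mu74} D. Mumford, \emph{Prym varieties I}, in: Contributions to analysis, Academic Press, 1974, 325--350.

\bibitem[Ro80]{Ro80} A. Roitman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. 111 (1980), 553--569.

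\bibitem[Sa88]{Sa88} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988), 849--995.

\bibitem[Sch88]{Sch88} C. Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. 65 (1988), 3--32.

\bibitem[V03]{V03} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[We81]{We81} G. Welters, \emph{Abel--Jacobi isogenies for certain types of Fano threefolds}, Mathematical Centre Tracts 141, Amsterdam, 1981.

\bibitem[We85]{We85} G. Welters, \emph{A theorem of Gieseker--Petri type for Prym varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) 18 (1985), 671--683.

\end{thebibliography}

\end{document}
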